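\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}

\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Mod}{Mod}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Bounds on the multiplicities of small dilatations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the number of pseudo-Anosov conjugacy classes on a surface $S$ that
share a dilatation $\lambda$ is bounded in terms of $\lambda^{|\chi(S)|}$ alone.
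In particular, the number of shortest closed geodesics in the moduli space of
curves of genus $g$ is bounded by an absolute constant. We also prove that all
equalities between the dilatations of fibrations of two given hyperbolic
$3$-manifolds come from finitely many linear maps.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The closed geodesics for the Teichm\"{u}ller metric on the moduli space $\cM_{g}$
correspond to the conjugacy classes of pseudo-Anosov mapping classes in genus $g$,
and the length of a geodesic is the logarithm of the dilatation. Penner \cite{Pen}
showed that the shortest length is of order $1/g$. The geodesics of length at most
$L/g$, with $L$ fixed, have since received much attention. Many of them can be
produced from the different fibrations of one $3$-manifold \cite{McM, Hir}.
Conversely, Farb, Leininger and Margalit \cite{FLM} proved that, once the
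singularities are removed, finitely many manifolds produce them all. An effective
version is due to Agol and Tsang \cite{Agol1, AT}. Leininger and Margalit
\cite{LM} deduced that the number of these geodesics is at most polynomial in $g$,
and showed that the degree of the polynomial must grow with $L$.

Less is known about how often a length is repeated. In the full length spectrum of
$\cM_{g}$ the multiplicities are unbounded \cite[Section~7]{Farb}. For the lengths
up to $L/g$, the best general upper bound that we know of is the polynomial one
that comes from counting all the short geodesics.

Here we obtain a bound that does not depend on $g$, and we describe how repetitions
arise.

\subsection{Notation}
\label{subsect:notation}

Our surfaces are connected, oriented and of finite type, with negative Euler
characteristic. Punctures are allowed and may be permuted. If $f \in \Mod(S)$ is
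pseudo-Anosov, then $\lambda(f)$ is its dilatation and $h(f)=\log \lambda(f)$ is
its entropy. For $L>0$, we let $\Psi_{L}$ be the set of conjugacy classes of
pseudo-Anosov elements with
\[
|\chi(S)| \, h(f) \leq L,
\]
where $S$ runs through one surface of each homeomorphism type.

By a \emph{manifold} we mean an orientable complete hyperbolic $3$-manifold, $M$,
of finite volume. We write $H^{1}(M)$ for $H^{1}(M;\bbR)$, $b_{1}(M)$ for its
dimension and $\| \cdot \|$ for the Thurston norm on it. This norm takes integer
values on integral classes. A subspace or a linear map is \emph{rational} if it is
defined over $\bbQ$.

By \cite{Thu}, the fibrations of $M$ over the circle with connected fibre
correspond to the primitive integral classes in finitely many disjoint open cones.
These are the \emph{fibred cones}. Each is the cone over the interior of a
top-dimensional face of the unit ball, so the norm is linear on its closure. A
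primitive class $\xi$ in a fibred cone $C$ has a fibre of Euler characteristic
$-\| \xi \|$ and a pseudo-Anosov monodromy, whose entropy we denote by $h(\xi)$.
Fried \cite{Fried} showed that $h$ extends to a continuous positive function on $C$
satisfying
\begin{equation}
\label{eq:homog}
h(s\xi)=h(\xi)/s \quad \text{for all $s>0$.}
\end{equation}

All constants implied by the $O$-notation are absolute.

\subsection{Questions}

Farb \cite[Section~7]{Farb} asked the following about the bottom of the spectrum.

\begin{question}
\label{q:farb}
On the closed surface of genus $g$, is the pseudo-Anosov mapping class of least
dilatation unique up to conjugacy?
\end{question}

For genus two, see Lanneau and Thiffeault \cite{LT}. Taking inverses and mirror
images preserves the dilatation, so some repetition is to be expected. It is
therefore natural to ask for a bound, and to do so for all the short geodesics.

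\begin{question}
\label{q:bounded}
For fixed $L$, are the multiplicities of the lengths up to $L/g$ in $\cM_{g}$
bounded independently of $g$?
\end{question}

\subsection{Results}

Our first theorem gives a positive answer to Question~\ref{q:bounded}. It treats
all surfaces at once, and it also limits the rational linear relations among the
lengths.

\begin{theorem}
\label{thm:bound}
There is an absolute constant $c$ with the following property. Let $L \geq 1$ and
let $E$ be a $\bbQ$-subspace of $\bbR$ of finite dimension $r \geq 1$. Then at most
\[
\exp \left( re^{cL} \right)
\]
elements of $\Psi_{L}$ have their entropy in $E$.
\end{theorem}

\begin{corollary}
\label{cor:moduli}
Let $g \geq 2$.

\noindent
{\rm (a)} If $L \geq 1$ and $\ell \leq L/g$, then at most
$\exp \left( e^{2cL} \right)$ closed geodesics in $\cM_{g}$ have length $\ell$.

\noindent
{\rm (b)} The number of conjugacy classes of least dilatation on the closed surface
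of genus $g$ is bounded by an absolute constant.
\end{corollary}

Part~(b) does not decide Question~\ref{q:farb} itself, as our constant is large.
Nor do we determine the true growth in $L$ of the bound in part~(a). We show in
Subsection~\ref{subsect:lower} that it is at least
$\exp \left( c_{0}L \log L \right)$, for some $c_{0}>0$, even if we consider only
arbitrarily large $g$.

Our second theorem explains where equal dilatations come from. It needs no
smallness assumption.

\begin{theorem}
\label{thm:linear}
Let $C$ and $C'$ be fibred cones of manifolds $M$ and $M'$, with entropy functions
$h$ and $h'$. There are finitely many rational subspaces $U_{j} \subseteq H^{1}(M)$
and injective rational linear maps $T_{j}: U_{j} \rightarrow H^{1}(M')$ such that
the following hold.

\noindent
{\rm (a)} For each $j$, we have
$T_{j} \left( U_{j} \cap C \right)=T_{j} \left( U_{j} \right) \cap C'$, and
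$h' \circ T_{j}=h$ on $U_{j} \cap C$.

\noindent
{\rm (b)} If $\xi \in C$ and $\xi' \in C'$ are rational classes with
$h(\xi)=h'(\xi')$, then $\xi \in U_{j}$ and $\xi'=T_{j}\xi$ for some $j$.
\end{theorem}

For a single cone, this gives the exact answer for all classes outside a few
subspaces. Let $G(C)$ be the group of rational linear automorphisms of $H^{1}(M)$
that preserve both $C$ and $h$.

\begin{theorem}
\label{thm:one-mfd}
Let $M$ be a manifold and let $C$ be a fibred cone of $M$.

\noindent
{\rm (a)} There is a number $N(M)$ such that, for every real $s$, at most $N(M)$
primitive fibred classes of $M$ have their entropy in $\bbQ s$.

\noindent
{\rm (b)} The group $G(C)$ is finite. There is a finite union, $Z$, of proper
rational subspaces of $H^{1}(M)$ such that, for rational classes
$\xi \in C \setminus Z$ and $\xi' \in C$, the ratio $h(\xi')/h(\xi)$ is rational if
and only if $\xi'$ is a multiple of $T\xi$ for some $T \in G(C)$.

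\noindent
{\rm (c)} Suppose that $b_{1}(M)=2$. Then $|G(C)| \leq 2$. So, for all but finitely
many primitive classes $\xi \in C$, at most one other primitive class in $C$ has
its entropy in $\bbQ h(\xi)$.
\end{theorem}

In particular, at most $N(M)$ fibrations of $M$ have the same dilatation, and at
most $N(M)$ have the same value of $\| \xi \| h(\xi)$. The example in
Subsection~\ref{subsect:braid} shows that part~(c) is best possible and that the
exceptions in it cannot be omitted.

\subsection{Method of proof}

McMullen \cite{McM} showed that the fibrations in a cone give points on the
hypersurface defined by the Teichm\"{u}ller polynomial. We use three properties of
these points. Their coordinates are rational powers of the dilatation. Their
heights are bounded in terms of $L$, because a dilatation is at least as large as
each of its conjugates. Finally, the strict convexity of the entropy means that no
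translate of a subtorus of positive dimension passes through any of them inside the
hypersurface.

The third property and a theorem of Amoroso and Viada \cite{AV} give a gap
principle: few of the points can be close together in the sense of heights. The
second property then lets us count the points by a packing argument. This way of
counting comes from work on unit equations, such as that of Schmidt \cite{Schm} and
of Beukers and Schlickewei \cite{BS}. For Theorem~\ref{thm:linear}, we use the first
property together with a theorem of Bombieri and Zannier on unlikely intersections.

Results on unlikely intersections have been applied to $3$-manifolds before, by
Jeon \cite{Jeon} in the study of Dehn fillings. The arithmetic of the entropy
function has also been studied by Sun \cite{Sun}, who considered the point of a
fibred face where it is least.

\subsection{Structure of this article}

The diophantine results that we need are in Section~\ref{sect:dio}.
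Section~\ref{sect:cones} turns mapping classes into algebraic points and ends with
the gap principle. In Section~\ref{sect:prop}, we prove
Proposition~\ref{prop:main}, which is the main step towards
Theorem~\ref{thm:linear}. The theorems are deduced in Section~\ref{sect:proofs}.
Section~\ref{sect:egs} has examples that limit how far they can be improved.

\section{Diophantine Results for Subvarieties of Tori}
\label{sect:dio}

Let $\hgt(\alpha)$ be the absolute logarithmic Weil height of an algebraic number
$\alpha$. For $x=\left( x_{1},\ldots,x_{k} \right) \in \bbG_{m}^{k}(\Qbar)$, put
\[
\hgt(x)=\hgt \left( x_{1} \right)+\cdots+\hgt \left( x_{k} \right).
\]
This is at least the height of the projective point
$\left( 1:x_{1}:\cdots:x_{k} \right)$. Products and quotients of points are taken
coordinate by coordinate. For a vector $v$, we write
$z^{v}=\left( z^{v_{1}},\ldots,z^{v_{k}} \right)$.

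We start with the packing argument.

\begin{lemma}
\label{lem:packing}
Let $E$ be a $\bbQ$-subspace of $\bbR$ of dimension $r$ and let $B,\epsilon>0$.
Suppose that $X$ is a set of points of height at most $B$ in $\bbG_{m}^{k}(\Qbar)$
whose coordinates are positive real numbers with logarithms in $E$. Then there is a
subset $X_{0} \subseteq X$, with at most $(1+2B/\epsilon)^{rk}$ elements, such that
each $x \in X$ satisfies $\hgt \left( x/x_{0} \right) \leq \epsilon$ for some
$x_{0} \in X_{0}$.
\end{lemma}

\begin{proof}
The points whose coordinates are positive algebraic numbers with logarithms in $E$
form a $\bbQ$-vector space, $V$, of dimension at most $rk$. On $V$, we have
$\hgt(xy) \leq \hgt(x)+\hgt(y)$ and $\hgt \left( x^{q} \right)=|q|\hgt(x)$ for
$q \in \bbQ$. So $\hgt$ is a Lipschitz function of the coordinates with respect to
a basis, and it extends to a seminorm on $V \otimes \bbR$. Dividing by the kernel of
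this seminorm gives a normed space of dimension at most $rk$.

Take any points of $X$ whose mutual distances exceed $\epsilon$. The balls of radius
$\epsilon/2$ around them are disjoint and lie in the ball of radius $B+\epsilon/2$
around the origin. Comparing volumes, there are at most $(1+2B/\epsilon)^{rk}$ of
these points. We let $X_{0}$ be a maximal such set.
\end{proof}

The next lemma is a weakened form, for hypersurfaces, of the theorem of Amoroso and
Viada on points of small height \cite[Theorem~1.2]{AV}. It matters for us that the
bounds do not involve the coefficients of the polynomial or the field that they
generate.

\begin{lemma}
\label{lem:AV}
There is an absolute constant $c_{1}$ with the following property. Let $k \geq 2$,
let $F \in \Qbar \left[ x_{1},\ldots,x_{k} \right]$ be a non-zero polynomial of
degree at most $\delta$, where $\delta \geq 1$, and put
$\theta=(k\delta)^{c_{1}k^{3}}$. Then the zeros of $F$ in $\bbG_{m}^{k}(\Qbar)$ of
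height at most $1/\theta$ lie in a union of at most $\theta^{k}$ translates of
subtori, on each of which $F$ vanishes identically.
\end{lemma}

Here a single point counts as a translate of the trivial subtorus.

We also need the following theorem of Bombieri and Zannier, which had been
conjectured by Schinzel. Its proof is in Zannier's appendix to \cite{Schi}.

\begin{lemma}
\label{lem:BZ}
Let $P,Q \in \bbZ \left[ x_{1},\ldots,x_{m} \right]$ be coprime. There is a finite
set of non-zero vectors $v \in \bbZ^{m}$, depending only on $P$ and $Q$, with the
following property. If $a \in \bbZ^{m}$, if $z$ is a non-zero algebraic number that
is not a root of unity, and if $P \left( z^{a} \right)=Q \left( z^{a} \right)=0$,
then $v \cdot a=0$ for one of these vectors.
\end{lemma}

\section{Lemmas about Fibred Cones}
\label{sect:cones}

\subsection{The Teichm\"{u}ller polynomial}

Let $C$ be a fibred cone of $M$ and let $H$ be $H_{1}(M;\bbZ)$ modulo torsion. We
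regard an element $\Theta=\sum_{\gamma} a_{\gamma}\gamma$ of $\bbZ[H]$ as a function
on $H^{1}(M)$ by putting
\[
\Theta(\eta)=\sum_{\gamma} a_{\gamma}e^{\eta(\gamma)}.
\]

The known facts that we use are gathered in the following lemma.

\begin{lemma}
\label{lem:teich}
{\rm (a)} The function $h$ is real-analytic on $C$. The function $1/h$ is strictly
concave on $\{ \xi \in C: \| \xi \|=1 \}$ and tends to $0$ at the boundary of $C$.

\noindent
{\rm (b)} There is an element $\Theta \in \bbZ[H]$ such that, for every rational
$\xi \in C$, the function $s \mapsto \Theta(s\xi)$ has a simple zero at $s=h(\xi)$.

\noindent
{\rm (c)} If $b_{1}(M) \geq 2$, then $\Theta$ can be chosen so that
$\left| \xi(\gamma)-\xi(\gamma') \right| \leq 3\| \xi \|$ for all
$\xi \in \overline{C}$ and all $\gamma,\gamma'$ in the support of $\Theta$.
\end{lemma}

\begin{proof}
Part~(a) is due to Fried \cite{Fried}, Matsumoto \cite{Mat} and McMullen
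\cite[Section~5]{McM}.

By \eqref{eq:homog}, it is enough to prove part~(b) for primitive classes. If
$b_{1}(M)=1$, then $C$ has just one primitive class and we take the minimal
polynomial of its dilatation.

If $b_{1}(M) \geq 2$, we take the Teichm\"{u}ller polynomial of $C$. Let $\xi \in C$
be primitive, with fibre $S$ and dilatation $\lambda$. Choose a basis $(t,u)$ of
$H$, where $t$ is a basis of $\ker \xi$ and $\xi(u)=1$. McMullen's determinant
formula \cite[Theorems~3.4 and 3.6]{McM} expresses $\Theta$ in terms of an invariant
train track $\tau \subset S$. It shows that $\Theta$ is, up to a unit, a polynomial
in $u$ of degree $-\chi(\tau)$ that divides $\det (uI-A(t))$. Here $A(t)$ is a
matrix of Laurent polynomials and $A(1)$ is a Perron--Frobenius matrix with leading
eigenvalue $\lambda$. By \cite[Theorem~5.1]{McM}, $\Theta$ vanishes at
$(t,u)=(1,\lambda)$. Since $\lambda$ is a simple root of $\det (uI-A(1))$, part~(b)
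follows.

Each complementary region of $\tau$ has index at most $-1/2$, and these indices add
up to $\chi(S)$. So there are at most $2|\chi(S)|$ regions, and
$-\chi(\tau) \leq 3|\chi(S)|=3\| \xi \|$. This is part~(c) for primitive
$\xi \in C$. It extends to $\overline{C}$ by homogeneity and continuity.
\end{proof}

We fix such a $\Theta$ for each fibred cone, and put
\[
\Sigma=\{ \eta \in C: h(\eta)=1 \}.
\]
By \eqref{eq:homog}, the ray through $\xi \in C$ meets $\Sigma$ in the single point
$h(\xi)\xi$.

\begin{lemma}
\label{lem:sigma}
{\rm (a)} The set $\Sigma$ contains no line segment.

\noindent
{\rm (b)} If $\xi \in C$ is rational, then $h(\xi)\xi$ has a neighbourhood in which
the zeros of $\Theta$ are precisely the points of $\Sigma$.
\end{lemma}

\begin{proof}
(a) Let $\eta_{0}$ and $\eta_{1}$ be distinct points of $\Sigma$, with norms $n_{0}$
and $n_{1}$. They lie on different rays, so
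$\left( \eta_{0}+\eta_{1} \right)/\left( n_{0}+n_{1} \right)$ is a proper convex
combination of the distinct points $\eta_{0}/n_{0}$ and $\eta_{1}/n_{1}$. From
Lemma~\ref{lem:teich}(a) and \eqref{eq:homog}, we obtain
$1/h \left( \eta_{0}+\eta_{1} \right)>2$. Hence the midpoint of $\eta_{0}$ and
$\eta_{1}$ is not in $\Sigma$.

(b) We have $\Theta(h(\zeta)\zeta)=0$ for all rational $\zeta \in C$ and so, by
continuity, for all $\zeta \in C$. Thus $\Theta$ vanishes on $\Sigma$.

Put $\eta=h(\xi)\xi$. The function $s \mapsto \Theta(s\eta)$ has a simple zero at
$s=1$. By the implicit function theorem, there is an interval around $1$ in which
$s \mapsto \Theta(s\zeta)$ has only one zero, for all $\zeta$ close to $\eta$. This
zero is $h(\zeta)$, since $h$ is continuous. So if $\zeta$ is close to $\eta$ and
$\Theta(\zeta)=0$, then $h(\zeta)=1$.
\end{proof}

\subsection{Representing the elements of $\Psi_{L}$}

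For a pseudo-Anosov map $f$ on $S$, let $S^{\circ}$ be the complement in $S$ of the
singularities of the invariant foliations, and let $f^{\circ}$ be the restriction of
$f$ to $S^{\circ}$. By the Euler--Poincar\'{e} formula, at most $2|\chi(S)|$ points
are removed. Hence
\begin{equation}
\label{eq:puncture}
\left| \chi \left( S^{\circ} \right) \right| \leq 3|\chi(S)|
\quad \text{and} \quad
h \left( f^{\circ} \right)=h(f).
\end{equation}

For a positive integer $n$, an \emph{$n$-chart} will mean a tuple
$\left( M,C,\xi_{1},\ldots,\xi_{k} \right)$, where $M$ is a manifold with at most
$4n$ cusps, $C$ is a fibred cone of $M$, $1 \leq k \leq 2n$, and
$\xi_{1},\ldots,\xi_{k}$ are linearly independent integral classes in $\overline{C}$
of norm at most $n3^{n}$. A \emph{class of the chart} is a primitive integral class
$\xi \in C$ of the form
\begin{equation}
\label{eq:coords}
\xi=q_{1}\xi_{1}+\cdots+q_{k}\xi_{k} \quad \text{with $q_{1},\ldots,q_{k}>0$.}
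\end{equation}
Note that the $q_{i}$'s are then rational.

\begin{proposition}
\label{prop:charts}
There is an absolute constant $c_{2} \geq 1$ with the following property. Let
$L \geq 1$ and $n=\left\lceil e^{c_{2}L} \right\rceil$. There is a list of
$\exp \left( O \left( n^{2} \right) \right)$ $n$-charts such that, for every
$f \in \Psi_{L}$, the map $f^{\circ}$ is the monodromy of a class of one of them.
Each class of a chart arises in this way from at most $2^{4n+1}$ elements of
$\Psi_{L}$.
\end{proposition}

\begin{proof}
Let $M$ be the mapping torus of $f^{\circ}$, let $\xi$ be the class of the fibre and
let $C$ be the fibred cone containing $\xi$. Agol \cite{Agol1} constructed a taut
ideal triangulation of $M$ that carries the fibre. Agol and Tsang \cite{AT} proved
that its number of tetrahedra, $m$, is bounded by a fixed polynomial in
$\lambda(f)^{|\chi(S^{\circ})|}$. So, by \eqref{eq:puncture}, we have $m \leq n$ if
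$c_{2}$ is large enough. The triangulation has $2m$ faces and $m$ edges, and $M$ has
at most $4m$ cusps.

The faces are co-oriented and form a branched surface. Consider the vectors
$w \in \bbR^{2m}$ of non-negative weights on the faces for which the weights on the
two sides of each edge have the same sum. These conditions form a system $Bw=0$,
where $B$ is an $m \times 2m$ integer matrix. As a face has three edges, the
absolute values of the entries in each column of $B$ add up to at most $3$.

A solution $w$ determines a class $[w] \in H^{1}(M)$, which depends linearly on $w$.
Let $|w|$ be the sum of the weights. If $w$ is integral, then $[w]$ is the class of a
carried surface made of $|w|$ ideal triangles. Lackenby \cite[Theorem~3]{Lac} proved
that such a surface is taut, so
\begin{equation}
\label{eq:taut}
\| [w] \|=|w|/2.
\end{equation}

An extreme ray of the cone of non-negative solutions is determined by its support,
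since the solutions of $Bw=0$ that vanish off this support form a line. So there are
at most $4^{m}$ extreme rays. By Cramer's rule, each has an integral generator whose
non-zero entries are, up to sign, minors of $B$. These are at most $3^{m}$ in
absolute value. By \eqref{eq:taut}, the class of such a generator has norm at most
$m3^{m}$.

We now write the weight vector of the fibre as a positive combination of some of
these generators. This gives $\xi=\sum p_{i}\xi_{i}$, where the $\xi_{i}$'s are
their classes and $p_{i}>0$. From \eqref{eq:taut}, we also have
$\| \xi \|=\sum p_{i} \left\| \xi_{i} \right\|$. Let $\phi$ be the linear form that
agrees with the norm on $C$. Then $\phi(\eta) \leq \| \eta \|$ for all $\eta$, with
equality only on $\overline{C}$. As $\phi(\xi)=\| \xi \|$, each $\xi_{i}$ lies in
$\overline{C}$. By Carath\'{e}odory's theorem, $\xi$ is a positive combination of
linearly independent classes $\xi_{1},\ldots,\xi_{k}$ among them, and $k \leq 2m$.
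So $\xi$ is a class of an $n$-chart.

Next we count the charts obtained. There are at most $(4m)^{2m}$ ways to pair the
faces of $m$ tetrahedra, and at most $12$ ways to glue and co-orient each pair. So
there are at most $n(48n)^{2n}$ triangulations. For each of them, there are at most
$\left( 4^{n}+1 \right)^{2n}$ choices of $\xi_{1},\ldots,\xi_{k}$. These choices
determine $C$, because $C$ contains $\xi_{1}+\cdots+\xi_{k}$. Indeed, this class is
the sum of a small positive multiple of $\xi$ and an element of $\overline{C}$.

Lastly, a class of a chart determines $\left( S^{\circ},f^{\circ} \right)$ up to
homeomorphism. To recover the conjugacy class of $f$, it remains to choose an
orientation and to say which orbits of punctures are to be filled in. These orbits
correspond to the cusps of $M$, so there are at most $2^{4n+1}$ possibilities.
\end{proof}

\subsection{Upper bounds for heights}

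Fix an $n$-chart. Let $\xi$ be a class of it, written as in \eqref{eq:coords}, and
let $\lambda=e^{h(\xi)}$ be its dilatation. We associate to $\xi$ the point
\begin{equation}
\label{eq:x-defn}
x(\xi)=\left( \lambda^{q_{1}},\ldots,\lambda^{q_{k}} \right)
\in \bbG_{m}^{k}(\Qbar),
\end{equation}
where we take positive real powers. This point determines the ray through $\xi$.
Since $\xi$ is primitive, different classes of the chart give different points.

\begin{lemma}
\label{lem:height}
We have $\hgt(x(\xi)) \leq \| \xi \| h(\xi)$.
\end{lemma}

\begin{proof}
The dilatation is the leading eigenvalue of an integral Perron--Frobenius matrix.
So it is an algebraic integer whose conjugates all have absolute value at most
$\lambda$, and therefore $\hgt(\lambda) \leq \log \lambda=h(\xi)$. The norm is linear
on $\overline{C}$ and $\left\| \xi_{i} \right\| \geq 1$, so
\[
\hgt(x(\xi))=\hgt(\lambda) \sum_{i} q_{i}
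\leq h(\xi) \sum_{i} q_{i} \left\| \xi_{i} \right\|
=\| \xi \| h(\xi). \qedhere
\]
\end{proof}

\subsection{Gap Principle}

We can now show that the points $x(\xi)$ do not cluster.

\begin{lemma}
\label{lem:gap}
Fix an $n$-chart with $k \geq 2$. Put $\delta=3kn3^{n}$ and
$\theta=(k\delta)^{c_{1}k^{3}}$. For any $x_{0} \in \bbG_{m}^{k}(\Qbar)$, at most
$\theta^{k}$ classes $\xi$ of the chart satisfy
\[
\hgt \left( x(\xi)/x_{0} \right) \leq 1/\theta.
\]
\end{lemma}

\begin{proof}
We may assume that the chart has at least one class. Put
\[
F(x)=\sum_{\gamma} a_{\gamma} x_{1}^{\xi_{1}(\gamma)} \cdots x_{k}^{\xi_{k}(\gamma)},
\]
so that
$F \left( e^{y} \right)=\Theta \left( y_{1}\xi_{1}+\cdots+y_{k}\xi_{k} \right)$ for
$y \in \bbR^{k}$. By Lemma~\ref{lem:teich}(b), we have $F(x(\xi))=0$ for every class
$\xi$ of the chart. By Lemma~\ref{lem:teich}(c), $F$ is a Laurent monomial times a
polynomial of degree at most $\delta$.

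Suppose that $F$ vanishes on a translate of a subtorus of positive dimension that
contains $x(\xi)$. Then there is a non-zero $v \in \bbZ^{k}$ such that
$F \left( x(\xi)z^{v} \right)=0$ for all $z \in \bbC^{*}$. Taking $z=e^{s}$, we find
that
\[
\Theta \left( h(\xi)\xi+s \left( v_{1}\xi_{1}+\cdots+v_{k}\xi_{k} \right) \right)=0
\]
for all real $s$. The $\xi_{i}$'s are linearly independent, so
Lemma~\ref{lem:sigma}(b) gives a line segment in $\Sigma$. This contradicts
Lemma~\ref{lem:sigma}(a). Hence there is no such translate and, in particular,
$F \neq 0$.

We apply Lemma~\ref{lem:AV} to $F \left( x_{0}x \right)$, with the monomial factor
removed. The points $x(\xi)/x_{0}$ of height at most $1/\theta$ lie in at most
$\theta^{k}$ translates of subtori on which this polynomial vanishes. We have just
seen that any such translate containing one of these points consists of that point
alone.
\end{proof}

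\section{Proposition~\ref{prop:main} and its proof}
\label{sect:prop}

In this section, $C$ and $C'$ are as in Theorem~\ref{thm:linear}. We use $\Theta'$
and $\Sigma'$ for the objects attached to $C'$.

A \emph{coincidence} is a rational point $(\xi,\xi') \in C \times C'$ with
$h(\xi)=h'(\xi')$. We say that a rational subspace $W$ of
$H^{1}(M) \oplus H^{1}(M')$ is \emph{isentropic} if it meets $C \times C'$ and
$h(\xi)=h'(\xi')$ for every $(\xi,\xi') \in W \cap (C \times C')$.

\begin{proposition}
\label{prop:main}
For every rational subspace $W$ of $H^{1}(M) \oplus H^{1}(M')$, the coincidences in
$W$ lie in finitely many isentropic subspaces.
\end{proposition}

\subsection{Prerequisites}

We use induction on $m=\dim W$. There is nothing to prove if $W$ contains no
coincidence, as happens when $m=0$. So we assume that it contains one. By
\eqref{eq:homog}, positive rational multiples of coincidences are coincidences, and
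we need only consider the integral ones.

Choose a basis
$\left( \omega_{1},\omega_{1}' \right),\ldots,\left( \omega_{m},\omega_{m}' \right)$
of the lattice of integral points of $W$, and use it to identify $W$ with
$\bbR^{m}$. Put
\[
F(x)=\sum_{\gamma} a_{\gamma} x_{1}^{\omega_{1}(\gamma)} \cdots x_{m}^{\omega_{m}(\gamma)},
\]
and define $F'$ in the same way from $\Theta'$ and the $\omega_{i}'$'s. If
$y \in \bbR^{m}$ corresponds to $(\eta,\eta') \in W$, then
\begin{equation}
\label{eq:restrict}
F \left( e^{y} \right)=\Theta(\eta)
\quad \text{and} \quad
F' \left( e^{y} \right)=\Theta'(\eta').
\end{equation}

For a coincidence $a \in \bbZ^{m}$, let $s_{a}$ be the common value of the two
entropies and put $\lambda_{a}=e^{s_{a}}$. This is a positive rational power of a
dilatation, so it is algebraic and greater than $1$. By Lemma~\ref{lem:teich}(b),
both $s \mapsto F \left( e^{sa} \right)$ and $s \mapsto F' \left( e^{sa} \right)$
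have a simple zero at $s=s_{a}$. In particular, neither $F$ nor $F'$ is zero. We can
therefore write
\[
F=DP \quad \text{and} \quad F'=DQ,
\]
where $D$ is a Laurent polynomial with integer coefficients and
$P,Q \in \bbZ \left[ x_{1},\ldots,x_{m} \right]$ are coprime.

There are two cases.

\subsection{$D \left( \lambda_{a}^{a} \right)=0$ for some integral coincidence, $a$}

We show that $W$ itself is isentropic. Let $(\xi,\xi')$ be the point of $W$
corresponding to $a$.

The zero of $s \mapsto D \left( e^{sa} \right)$ at $s_{a}$ is simple, because $D$
divides $F$. By the implicit function theorem, there is a continuous real function
$s(y)$, defined for $y \in \bbR^{m}$ close to $a$, with $s(a)=s_{a}$ and
$D \left( e^{s(y)y} \right)=0$. Let $y$ correspond to $(\eta,\eta')$. From
\eqref{eq:restrict}, we have
\[
\Theta(s(y)\eta)=0 \quad \text{and} \quad \Theta'(s(y)\eta')=0.
\]

As $y$ tends to $a$, the points $s(y)\eta$ and $s(y)\eta'$ tend to $h(\xi)\xi$ and
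$h'(\xi')\xi'$. So Lemma~\ref{lem:sigma}(b) shows that $s(y)\eta \in \Sigma$ and
$s(y)\eta' \in \Sigma'$ when $y$ is close enough to $a$. That is,
\[
h(\eta)=s(y)=h'(\eta').
\]

Thus $h(\eta)-h'(\eta')$ vanishes on a non-empty open subset of
$W \cap (C \times C')$. This set is convex and the function is real-analytic on it,
so the function vanishes on all of it.

\subsection{$D \left( \lambda_{a}^{a} \right) \neq 0$ for every integral coincidence, $a$}

In this case,
$P \left( \lambda_{a}^{a} \right)=Q \left( \lambda_{a}^{a} \right)=0$ for every
integral coincidence in $W$. Since $\lambda_{a}$ is not a root of unity,
Lemma~\ref{lem:BZ} shows that all of these coincidences lie in finitely many
rational hyperplanes of $W$. We apply the inductive hypothesis to each hyperplane,
and Proposition~\ref{prop:main} follows. \qed

\section{Proofs of the Theorems}
\label{sect:proofs}

\subsection{Proof of Theorem~\ref{thm:bound}}

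Take $n$ and the list of charts from Proposition~\ref{prop:charts}. By
\eqref{eq:puncture}, an element of $\Psi_{L}$ with its entropy in $E$ gives a class
$\xi$ of one of these charts satisfying
\begin{equation}
\label{eq:count}
\| \xi \| h(\xi) \leq 3L \quad \text{and} \quad h(\xi) \in E.
\end{equation}

We count such classes in a single chart. If $k=1$, there is at most one, since $\xi$
is primitive.

Suppose that $k \geq 2$ and let $\theta$ be as in Lemma~\ref{lem:gap}. Let $X$ be
the set of points $x(\xi)$ for the classes satisfying \eqref{eq:count}. By
\eqref{eq:x-defn}, the logarithms of their coordinates lie in $E$. By
Lemma~\ref{lem:height}, their heights are at most $3L$. We apply
Lemma~\ref{lem:packing} with $B=3L$ and $\epsilon=1/\theta$, and then
Lemma~\ref{lem:gap} to each $x_{0} \in X_{0}$. This gives
\[
|X| \leq \theta^{k} (1+6L\theta)^{rk}.
\]
Here $k \leq 2n$, $L \leq n$ and $\log \theta=O \left( n^{4} \right)$. So the chart
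has at most $\exp \left( O \left( rn^{5} \right) \right)$ classes satisfying
\eqref{eq:count}.

There are $\exp \left( O \left( n^{2} \right) \right)$ charts, and each class comes
from at most $2^{4n+1}$ elements of $\Psi_{L}$. So the total is still at most
$\exp \left( O \left( rn^{5} \right) \right)$. Since
$n=\left\lceil e^{c_{2}L} \right\rceil$ and $L \geq 1$, this is at most
$\exp \left( re^{cL} \right)$ for a suitable absolute constant $c$. \qed

\subsection{Proof of Corollary~\ref{cor:moduli}}

A closed geodesic of length $\ell \leq L/g$ in $\cM_{g}$ corresponds to an element of
$\Psi_{2L}$. So part~(a) follows from Theorem~\ref{thm:bound} with $E=\bbQ\ell$.
Penner \cite{Pen} proved that the least entropy in genus $g$ is at most
$(\log 11)/g$, so part~(b) follows from part~(a). \qed

\subsection{Proof of Theorem~\ref{thm:linear}}

We apply Proposition~\ref{prop:main} with $W=H^{1}(M) \oplus H^{1}(M')$. The theorem
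then follows from the next lemma.

\begin{lemma}
\label{lem:graph}
Every isentropic subspace is the graph of an injective rational linear map
$T: U \rightarrow H^{1}(M')$, where $U$ is a rational subspace of $H^{1}(M)$.
Moreover, $T(U \cap C)=T(U) \cap C'$, and $h' \circ T=h$ on $U \cap C$.
\end{lemma}

\begin{proof}
Let $W$ be isentropic and choose $(\eta,\eta') \in W \cap (C \times C')$. After
scaling, we may assume that $h(\eta)=h'(\eta')=1$. If $(0,v) \in W$, then
$h'(\eta'+sv)=h(\eta)=1$ for all small real $s$. So $v=0$, by
Lemma~\ref{lem:sigma}(a). In the same way, $(v,0) \in W$ implies that $v=0$. Hence
$W$ is the graph of an injective map $T$ on a subspace $U$. Both are rational, since
$W$ is.

The set $\{ \xi \in U \cap C: T\xi \in C' \}$ is non-empty and open in $U \cap C$,
and $h' \circ T=h$ on it. It is also closed in $U \cap C$, because $h$ is continuous
on $C$ while $h'$ tends to infinity at the boundary of $C'$. As $U \cap C$ is
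connected, this set is all of $U \cap C$. Thus $T(U \cap C) \subseteq T(U) \cap C'$.
Exchanging the roles of $C$ and $C'$ gives the opposite inclusion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:one-mfd}}

Let $\xi$ and $\xi'$ be rational classes in fibred cones of $M$, and suppose that
$q=h(\xi')/h(\xi)$ is rational. Then $q\xi'$ is a rational class with the same
entropy as $\xi$. So
\begin{equation}
\label{eq:multiple}
q\xi'=T_{j}\xi
\end{equation}
for one of the maps that Theorem~\ref{thm:linear} provides for this pair of cones.

(a) Let $N(M)$ be the total number of these maps, taken over the finitely many
ordered pairs of fibred cones of $M$. For a given $\xi$, equation~\eqref{eq:multiple}
leaves at most $N(M)$ possible rays for $\xi'$, and each ray contains at most one
primitive class.

(b) We take $C'=C$. If $U_{j}=H^{1}(M)$, then $T_{j} \in G(C)$ by
Theorem~\ref{thm:linear}(a). Let $Z$ be the union of the other $U_{j}$'s. For
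$\xi \notin Z$, equation~\eqref{eq:multiple} shows that $\xi'$ is a multiple of
$T\xi$ for some $T \in G(C)$. Conversely, if the rational class $\xi'$ is a multiple
of $T\xi$, then it is a rational multiple and $h(\xi')/h(\xi)$ is rational.

Now let $T \in G(C)$. By Theorem~\ref{thm:linear}(b), the rational points of $C$ are
covered by the finitely many subspaces
$\left\{ \xi \in U_{j}: T_{j}\xi=T\xi \right\}$. These points are dense in an open
set, so one of the subspaces is all of $H^{1}(M)$. Hence $T$ is one of the $T_{j}$'s
and $G(C)$ is finite.

(c) Here $G(C)$ permutes the two boundary rays of $C$. An element that preserves both
rays is diagonalisable with positive eigenvalues. It has finite order, so it is the
identity. Thus $|G(C)| \leq 2$. The set $Z$ lies in finitely many lines, so it
contains only finitely many primitive classes. The last assertion now follows from
part~(b). \qed

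\section{Examples}
\label{sect:egs}

\subsection{Examples for Theorem~\ref{thm:bound}: growth in $L$}
\label{subsect:lower}

Coverings produce many mapping classes with the same dilatation.

\begin{proposition}
There is a constant $c_{0}>0$ such that, for every sufficiently large $L$, there are
infinitely many $g$ for which at least $\exp \left( c_{0}L \log L \right)$ elements
of $\Psi_{L}$ on the closed surface of genus $g$ have the same dilatation.
\end{proposition}

\begin{proof}
Start with a closed non-arithmetic manifold. By Agol's theorem \cite{Agol2}, it has a
finite cover $M$ that fibres and whose fundamental group, $\Gamma$, maps onto the free
group $F_{2}$. By Margulis' theorem (see \cite[Chapter~10]{MR}), $\Gamma$ has finite
index, say $m$, in its commensurator in the isometry group of hyperbolic space.

We have $b_{1}(M) \geq 2$, and $\| \xi \| h(\xi)$ is continuous and constant along
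rays. So there is a number $L_{0}$ such that infinitely many primitive fibred classes
$\xi$ of $M$ satisfy $\| \xi \| h(\xi) \leq L_{0}$. Their norms are unbounded. Fix
one of them.

Put $d=\left\lfloor L/L_{0} \right\rfloor$. For large $d$, Dixon's theorem \cite{Dix}
shows that at least half of the $(d!)^{2}$ homomorphisms from $F_{2}$ to the
symmetric group $S_{d}$ have an image containing $A_{d}$. They give at least $d!/2$
conjugacy classes of subgroups of index $d$ in $\Gamma$. In each case, the image of
$\ker \xi$ contains the commutator subgroup of $A_{d}$, which is $A_{d}$. So the
fibre of $\xi$ lifts to a connected surface in the corresponding cover of $M$. This
surface has Euler characteristic $-d\| \xi \|$ and its monodromy has entropy
$h(\xi)$. Hence the monodromy lies in $\Psi_{L}$.

If two of these monodromies are conjugate, then the two covers are homeomorphic. By
Mostow rigidity, the two subgroups are then conjugate in the commensurator of
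$\Gamma$. So we obtain at least $d!/(2m)$ different elements of $\Psi_{L}$, all on
the same surface and all with the same dilatation.
\end{proof}

Since $2g-2 \geq g$, the corresponding geodesics in $\cM_{g}$ have length at most
$L/g$.

\subsection{Examples for Theorem~\ref{thm:bound}: bounded volume}

The bound on $|\chi(S)|h(f)$ cannot be replaced by a bound on the volume of the
mapping torus. On the once-punctured torus, consider
\[
\begin{pmatrix} 1 & p \\ 0 & 1 \end{pmatrix}
\begin{pmatrix} 1 & 0 \\ q & 1 \end{pmatrix}
\quad \text{with $1 \leq p \leq q$.}
\]
No two of these mapping classes are conjugate. Their mapping tori are Dehn fillings
of one manifold, so their volumes are bounded. But the trace is $2+pq$, so all the
factorisations of a given integer as $pq$ give the same dilatation.

\subsection{Examples for Theorem~\ref{thm:one-mfd}(c)}
\label{subsect:braid}

Let $M$ be the mapping torus of the braid $\sigma_{1}\sigma_{2}^{-1}$ on three
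strands, which has $b_{1}(M)=2$. In suitable coordinates, it has the fibred cone
$C=\{ (a,b): b>|a| \}$, and the dilatation, $\lambda_{a,b}$, of a primitive class
$(a,b)$ is the largest real root of
\[
x^{2b}-x^{b+a}-x^{b}-x^{b-a}+1.
\]
See \cite[Section~11]{McM} and \cite{Hir}. These polynomials also occur in \cite{LT}.

We have $\lambda_{a,b}=\lambda_{-a,b}$. So $G(C)$ has order $2$ and the bound in
Theorem~\ref{thm:one-mfd}(c) is attained. The theorem also shows that, once finitely
many pairs are discarded, the numbers $\lambda_{a,b}$ with $0 \leq a<b$ and
$\gcd(a,b)=1$ are pairwise multiplicatively independent.

Some pairs do have to be discarded. Writing
$\Lambda(x)=x^{10}+x^{9}-x^{7}-x^{6}-x^{5}-x^{4}-x^{3}+x+1$ for Lehmer's polynomial,
we have
\begin{align*}
x^{12}-x^{7}-x^{6}-x^{5}+1 &= \left( x^{2}-x+1 \right) \Lambda(x) \quad \text{and} \\
x^{14}-x^{11}-x^{7}-x^{3}+1 &= \left( x^{4}-x^{3}+x^{2}-x+1 \right) \Lambda(x).
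\end{align*}
Hence $\lambda_{1,6}=\lambda_{4,7}$.

\end{document}
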